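# Quantum Time-Space Tradeoffs for Verifying Matrix Products

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove quantum time-space tradeoffs for problems in linear algebra whose output is a single bit. The bounds hold for all bounded-error circuits with $T$ queries and $S$ qubits, including circuits that measure and discard qubits.

Let $A$ be a fixed, sufficiently rigid $m\times n$ matrix over a finite field, with $m\ge n$. Deciding whether $Ax=b$ takes $\Theta(n+\sqrt m)$ queries when memory is unlimited. We prove that $T=\Omega(\sqrt{mn/S})$, and we give a logarithmic-space algorithm with $O(\sqrt{mn})$ queries. The same bounds hold for deciding whether $m$ given values lie on a polynomial of degree less than $n$. For $m=n^2$, the complexity therefore rises from $\Theta(n)$ to $\tilde\Theta(n^{3/2})$ in logarithmic space, and $\tilde\Theta(n)$ qubits are necessary and sufficient for $O(n)$ queries. To our knowledge, these are the first natural decision problems whose small-space quantum query complexity is known up to logarithmic factors and is polynomially larger than their unrestricted complexity.

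We also prove that verifying $AB=C$ for $n\times n$ matrices requires $T=\Omega(n^{7/4}/\sqrt S)$ when $S$ is at most a small multiple of $\sqrt n$. Thus the $O(n^{5/3})$ bound of Buhrman and Špalek cannot be attained with $o(n^{1/6})$ qubits. The same holds for verifying inverses and for testing whether two matrices commute.

## 1 Introduction

How much quantum computers can help with linear algebra depends on how much memory they have. For *computing* matrix products the answer is known. Beame, Kornerup, and Whitmeyer [BKW24] showed that Abrahamson's classical time-space tradeoffs [Abr91] also hold for quantum circuits. There is therefore no asymptotic quantum query advantage for matrix-vector or matrix-matrix products at any space bound.

For *verifying* a product there is an advantage. Buhrman and Špalek [BŠ06] decide whether $AB=C$ with $O(n^{5/3})$ queries, which is now known to be optimal (see [Sen26, §10.33.9]). Classical algorithms need $\Theta(n^2)$ queries. However, the classical algorithm of Freivalds [Fre79] can be run in logarithmic space, while the quantum algorithm is a walk that stores polynomially many qubits. Similarly, one can verify $Ax=b$ for a fixed tall matrix $A$ by storing $x$ and running Grover search for a wrong entry of $b$. Do these speedups need the memory that they use?

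The standard method cannot answer this question. The tradeoffs in [KŠdW07, HM21, BKW24, BHK26] follow Borodin and Cook [BC82]. They cut the computation into segments and guess the memory at each cut, losing a factor $2^S$. This loss is affordable when a segment must produce more than $S$ correct output bits. With one output bit, the guessed memory could simply contain the answer. Aaronson [Aar21] singled out this obstacle among the open problems of quantum query complexity.

There has been recent progress. Hao, Huang, and Liu [HHL26] obtained a tradeoff for a problem with short output, and Gao, Ji, and Xie [GJX26] obtained one for a total Boolean function. Both problems were designed for the purpose. Magniez and Zur [MZ26] proved tight tradeoffs for collision finding and element distinctness, but only for label-symmetric algorithms. The closest work to ours is that of Ding, Dong, Liu, Wu, Yang, and Zhandry [DDL+26]. They proved $T^{5/2}S=\Omega(n^2)$ for the search version of element distinctness, for all algorithms. In logarithmic space this gives about $n^{4/5}$ queries, against an upper bound of $O(n)$.

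In this paper we show that fast quantum verification needs polynomial memory. For matrix-vector products we determine, up to logarithmic factors, both the memory needed for the full speedup and the best running time in small space.

| Problem | Unlimited space | Lower bound with $S$ qubits | Logarithmic space | Source |
|---|---|---|---|---|
| $Ax=b$, fixed rigid $m\times n$ matrix $A$ | $\Theta(n+\sqrt m)$ | $\Omega(\sqrt{mn/S})$ | $O(\sqrt{mn})$ | Theorem 3.1 |
| Do $m$ values have degree $<n$? | $\Theta(n+\sqrt m)$ | $\Omega(\sqrt{mn/S})$ | $O(\sqrt{mn})$ | Corollary 3.5 |
| $AB=C$ | $O(n^{5/3})$ | $\Omega(n^{7/4}/\sqrt S)$ | $O(n^2)$ | Theorem 4.1 |
| $AB=I$, $AB=BA$, $A^2=0$, $A^2=A$ | $O(n^{5/3})$ | $\Omega(n^{7/4}/\sqrt S)$ | $O(n^2)$ | Corollary 4.5 |
| Element distinctness (search) | $\Theta(n^{2/3})$ | $\Omega(n^{4/5}/S^{2/5})$ | $O(n)$ | [DDL+26] |

*Table 1. Query bounds proved here, with the closest earlier result. In the first row, $A$ is $(\Omega(n),\Omega(n))$-rigid. The lower bounds in the third and fourth rows are for $S\le c\sqrt n$.*

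**Our matrix-vector lower bound and method.** We compare a run on a correct input with a run on the same input with one entry changed, as in the hybrid argument of [BBBV97]. Summed over all possible changes, the squared distance that $t$ queries create between the runs can be of order $t^2$. This is what Grover search achieves. We show that if the correct inputs are $2t$-wise independent, then the sum is only $O(tS)$ on average, whatever $S$-qubit state the segment starts from. For rigid $A$ the pair $(x,Ax)$ is $\Omega(n)$-wise independent, so the segments can have length $\Omega(n)$.

Several tools come from [DDL+26]. They bound the increase of a progress measure in each segment, treating the incoming memory as advice. They control the advice by trace moments. In one step they apply Markov's polynomial inequality to a Taylor approximation of a noisy segment. Their input is a fully random function and their progress measure uses second differences. Two points are new here. First differences already give a tight bound for verification. Also, our estimate uses only *second* moments of a segment, so it survives limited independence and the segment length does not shrink as $S$ grows.

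**Our bound for matrix multiplication.** Correct triples $(A,B,AB)$ are only $O(n)$-wise independent, since one entry can be checked with $O(n)$ queries. The argument above then gives nothing beyond $n^{3/2}$. We nevertheless prove the $O(tS)$ bound for segments of length $t=\Theta(n^{3/2})$. The new ingredient is a decoder that infers from the recorded queries how each entry of $C$ has been used. It gives each row and each column a degree of trust, chosen so that one query changes its output very little.

**What we do not prove.** For $Ax=b$ at intermediate space, our best algorithm gains a factor of about $S^{1/4}$, while our lower bound permits $S^{1/2}$. For $AB=C$ we expect that logarithmic space forces $n^{2-o(1)}$ queries, but we reach only the exponent $7/4$. All our bounds are for finite fields, and none is superlinear in the input length.

## 2 Preliminaries

Throughout, $\mathbb F$ is a finite field of size $q$ and $\chi$ is a nontrivial additive character of $\mathbb F$. We write $|v|$ for the number of nonzero entries of a vector or matrix $v$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm. All hidden constants are independent of $\mathbb F$.

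A distribution on $\mathbb F^N$ is *$k$-wise independent* if every $k$ coordinates are jointly uniform. A scalar-, vector- or matrix-valued function of $z\in\mathbb F^N$ has *degree at most $t$* if it is a linear combination of the characters $\chi(\xi\cdot z)$ with $|\xi|\le t$. These characters are orthonormal under every $2t$-wise independent distribution.

We use the notion of rigidity from [Abr91, BKW24].

**Definition 2.1.** An $m\times n$ matrix is *$(k,k)$-rigid* if every submatrix with at most $k$ rows and at least $n-k$ columns has linearly independent rows.

**Proposition 2.2.** Let $m\ge n$.

(a) If $q\ge m+n$, then $m\times n$ Cauchy matrices over $\mathbb F$ exist and are $(\lfloor n/2\rfloor,\lfloor n/2\rfloor)$-rigid.

(b) All but a $q^{-n/2}$ fraction of the matrices in $\mathbb F^{m\times n}$ are $(k,k)$-rigid for $k=\lfloor n\log q/(4\log(mq))\rfloor$.

*Proof.* Part (a) holds because every square submatrix of a Cauchy matrix is nonsingular. For (b), a matrix $A$ that is not rigid satisfies $\gamma^TA=u$ for some $\gamma\ne0$ and $u$ with $|\gamma|,|u|\le k$. There are at most $(mq)^{2k}\le q^{n/2}$ such pairs. Each equation holds with probability $q^{-n}$. ∎

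**Proposition 2.3 (Markov's inequality).** Let $P$ be a polynomial of degree at most $d$ with matrix coefficients. If $\|P(\theta)\|\le B$ for all $\theta\in[0,a]$, then $\|P'(0)\|\le 2d^2B/a$.

This follows by applying the usual scalar inequality to $\operatorname{Re}\langle u,P(\theta)v\rangle$ for unit vectors $u,v$.

### 2.1 Time-space tradeoffs for single-output functions

**Space-bounded quantum circuits.** A query to $z\in\mathbb F^N$ is the unitary
$$O_z|i,p,w\rangle=\chi(pz_i)\,|i,p,w\rangle,\qquad i\in[N],\ p\in\mathbb F.$$
A circuit with space $S$ has a memory of $S$ qubits, which includes the query registers. It starts in an input-independent state and applies an arbitrary input-independent channel after each query. At the end it measures, and its answer must be correct with probability at least $2/3$. The other usual query conventions, including that of [BKW24], can be simulated with a constant-factor increase in $T$ and $S$.

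We replace each channel by an isometry $U_\tau$ that moves its discarded qubits to an environment, which is never touched again. A *segment* with $t$ queries is then an isometry
$$V(z)=U_tO_z\cdots U_1O_z$$
with domain $\mathbb C^{2^S}$. As a function of $z$ it has degree at most $t$.

**The sensitivity of a segment.** Fix a set $\mathcal E\subseteq[N]$ of coordinates. For $e\in\mathcal E$, let $z^e$ be $z$ with $1$ added to coordinate $e$. The *sensitivity operator* of $V$ is the positive semidefinite $2^S\times2^S$ matrix
$$K_V(z)=\sum_{e\in\mathcal E}\big(V(z^e)-V(z)\big)^\dagger\big(V(z^e)-V(z)\big).$$
Its norm accounts for every incoming state, including states that depend on $z$ and are entangled with the environment. The next lemma is the hybrid argument of [BBBV97], taken one segment at a time.

**Lemma 2.4.** Let $\mu$ be a distribution on inputs. Suppose that a circuit with $T$ queries accepts every $z$ in the support of $\mu$, and rejects $z^e$ for every such $z$ and every $e\in\mathcal E$. If every segment with at most $t$ queries satisfies $\mathbb E_{z\sim\mu}\|K_V(z)\|\le\sigma$, then
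$$\lceil T/t\rceil\sqrt\sigma\ \ge\ \sqrt{|\mathcal E|}/3.$$

*Proof.* Cut the circuit into segments $V_1,\dots,V_L$ with $L=\lceil T/t\rceil$. Let $\psi_r(z)$ be the joint state of the memory and the environment after $r$ segments. Then
$$\psi_L(z^e)-\psi_L(z)=\sum_{r=1}^L V_L(z^e)\cdots V_{r+1}(z^e)\,\big(V_r(z^e)-V_r(z)\big)\,\psi_{r-1}(z).$$
Give a family of vectors $\varphi_e(z)$ the norm $(\mathbb E_z\sum_e\|\varphi_e(z)\|^2)^{1/2}$. The later segments are isometries, so the $r$-th summand has squared norm
$$\mathbb E_z\big\langle\psi_{r-1}(z),\,(K_{V_r}(z)\otimes I)\,\psi_{r-1}(z)\big\rangle\le\sigma.$$
The acceptance probabilities on $z$ and $z^e$ differ by at least $1/3$, so $\|\psi_L(z^e)-\psi_L(z)\|\ge1/3$. The left side therefore has norm at least $\sqrt{|\mathcal E|}/3$. The triangle inequality finishes the proof. ∎

## 3 Verifying matrix-vector products

In this section $A\in\mathbb F^{m\times n}$ is fixed and may be built into the circuit. The input is $(x,b)\in\mathbb F^n\times\mathbb F^m$.

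**Theorem 3.1.** Let $A$ be $(k,k)$-rigid with $k\ge2$. Every quantum circuit with $T$ queries and space $S$ that decides whether $Ax=b$ satisfies
$$T\ge\frac1{120}\sqrt{\frac{mk}{S}}.$$

For a Cauchy matrix this is $T^2S=\Omega(mn)$. For almost all matrices over $\mathbb F_2$ it is $T^2S=\Omega(mn/\log m)$. Proposition A.1 gives algorithms that match it, up to logarithmic factors, at both ends of the space range.

The theorem is a case of a general statement.

**Theorem 3.2.** Let $f:\mathbb F^N\to\{0,1\}$, let $\mathcal E\subseteq[N]$ be nonempty, and let $\mu$ be $k$-wise independent with $k\ge2$. Suppose that $f(z)=1$ and $f(z^e)=0$ for all $z$ in the support of $\mu$ and all $e\in\mathcal E$. Then every quantum circuit with $T$ queries and space $S$ that computes $f$ satisfies
$$T>\lfloor k/2\rfloor\qquad\text{and}\qquad T\ge\frac1{120}\sqrt{\frac{|\mathcal E|\,k}{S}}.$$

Both theorems rest on the following key lemma, proved in Section 3.1.

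**Lemma 3.3.** Let $\mu$ be $2t$-wise independent. Every segment $V$ with at most $t$ queries and space $S$ satisfies $\mathbb E_{z\sim\mu}\|K_V(z)\|\le96\,tS$.

*Proof of Theorem 3.2 from Lemma 3.3.* Put $t=\lfloor k/2\rfloor$, so that $t\ge k/3$. If $T\le t$, then the acceptance probability has degree at most $k$. For fixed $e$, both $z$ and $z^e$ are $k$-wise independent, so they are accepted with the same average probability. This is a contradiction.

Hence $T>t$ and $\lceil T/t\rceil\le2T/t$. Lemmas 2.4 and 3.3 give $(2T/t)\sqrt{96\,tS}\ge\sqrt{|\mathcal E|}/3$. Therefore
$$T\ge\frac{1}{6\sqrt{96}}\sqrt{\frac{|\mathcal E|\,t}{S}}\ge\frac1{120}\sqrt{\frac{|\mathcal E|\,k}{S}}.\qquad∎$$

*Proof of Theorem 3.1.* Let $\mu$ be the distribution of $(x,Ax)$ for uniform $x$, and let $\mathcal E$ be the $m$ coordinates of $b$. Take $J\subseteq[n]$ and $I\subseteq[m]$ with $|I|+|J|\le k$. By rigidity, the submatrix $A_{I,[n]\setminus J}$ has rank $|I|$. So $(Ax)_I$ is uniform conditioned on any value of $x_J$. Thus $\mu$ is $k$-wise independent and Theorem 3.2 applies. ∎

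### 3.1 The sensitivity of small depth quantum circuits

We first describe the idea. Change each coordinate in $\mathcal E$ independently with probability $\theta$, and average the segment. The result is a bounded polynomial in $\theta$ whose derivative at $0$ controls the sensitivity. Markov's inequality on $[0,1]$ gives the familiar bound $O(t^2)$.

On the shorter interval $[0,S/(12t)]$, the terms of degree above $S$ are exponentially small in $S$, by Parseval's identity. They remain small after we pay for the dimension of the memory. So we may apply Markov's inequality with degree $S$ on that interval, which gives $O(tS)$.

*Proof of Lemma 3.3.* Write $V(z)=\sum_{|\xi|\le t}\widehat V(\xi)\,\chi(\xi\cdot z)$. These characters are orthonormal under $\mu$, and $V(z)$ is an isometry on $\mathbb C^{2^S}$. Hence
$$\sum_\xi\|\widehat V(\xi)\|_F^2=\mathbb E_z\|V(z)\|_F^2=2^S.\tag{1}$$

For $\theta\in[0,1]$, let $w$ be the random vector that is zero outside $\mathcal E$ and whose coordinates in $\mathcal E$ are independently $1$ with probability $\theta$ and $0$ otherwise. Define
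$$W_z(\theta)=\mathbb E_wV(z+w)=\sum_{|\xi|\le t}\widehat V(\xi)\,\chi(\xi\cdot z)\prod_{e\in\mathcal E}\big(1+\theta(\chi(\xi_e)-1)\big).\tag{2}$$
At most $t$ factors in each product differ from $1$. So $W_z(\theta)=\sum_{j=0}^tW_j(z)\,\theta^j$ is a polynomial of degree at most $t$. It is an average of isometries, so $\|W_z(\theta)\|\le1$ on $[0,1]$. Its linear coefficient is
$$W_1(z)=\sum_{e\in\mathcal E}\big(V(z^e)-V(z)\big).$$

Any two isometries $V,V'$ satisfy $(V'-V)^\dagger(V'-V)=-V^\dagger(V'-V)-(V'-V)^\dagger V$. Summing over $e$ gives $K_V=-V^\dagger W_1-W_1^\dagger V$, and so
$$\|K_V(z)\|\le2\|W_1(z)\|.\tag{3}$$
If $S>12t$, then Proposition 2.3 on $[0,1]$ gives $\|K_V(z)\|\le4t^2\le96\,tS$. We may therefore assume that $a=S/(12t)$ is at most $1$.

The coefficient of $\theta^j$ in each product in (2) has modulus at most $2^j\binom tj\le(6t/j)^j$. Orthonormality and (1) give, for $j\ge1$,
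$$\mathbb E_z\|W_j(z)\|\le\big(\mathbb E_z\|W_j(z)\|_F^2\big)^{1/2}\le2^{S/2}(6t/j)^j.$$
Let $R(z)=\sum_{j>S}\|W_j(z)\|\,a^j$. Then
$$\mathbb E_zR(z)\le2^{S/2}\sum_{j>S}\Big(\frac S{2j}\Big)^j\le2^{S/2}\,2^{-S}\le1.$$

The truncation $\sum_{j\le S}W_j(z)\theta^j$ has norm at most $1+R(z)$ on $[0,a]$, and its derivative at $0$ is $W_1(z)$. By Proposition 2.3,
$$\|W_1(z)\|\le\frac{2S^2}{a}\,(1+R(z))=24\,tS\,(1+R(z)).$$
Taking expectations and using (3) proves the lemma. ∎

### 3.2 Related time-space tradeoff lower bounds

**Corollary 3.4.** Let $\mathcal C\subseteq\mathbb F^m$ be any linear code with minimum distance at least $2$ and dual distance greater than $k\ge2$. Deciding membership in $\mathcal C$ with space $S$ requires $\Omega(k+\sqrt{mk/S})$ queries.

*Proof.* A uniform codeword is $k$-wise independent, and changing any one coordinate of a codeword gives a word outside $\mathcal C$. Apply Theorem 3.2 with $\mathcal E=[m]$. ∎

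**Corollary 3.5.** Let $2\le n<m\le q\le m^{O(1)}$, and fix $m$ distinct points of $\mathbb F$. Consider deciding whether $m$ given values at these points agree with a polynomial of degree less than $n$.

(a) With space $S$, this requires $\Omega(\sqrt{mn/S})$ queries.

(b) With space $O(\log m)$, it can be done with $O(\sqrt{mn})$ queries. This is optimal to within a factor $O(\sqrt{\log m})$.

(c) With unlimited space, the complexity is $\Theta(n+\sqrt m)$. For $m\ge n^2$, attaining this bound requires $\Omega(n)$ qubits, and $O(n\log m)$ qubits suffice.

*Proof.* The Reed–Solomon code has dual distance $n+1$, so Corollary 3.4 gives (a) and also $T=\Omega(n)$. Distinguishing the zero word from words of weight one takes $\Omega(\sqrt m)$ queries [BBBV97]. Interpolation expresses the last $m-n$ values of a codeword as a fixed linear function of the first $n$, so the upper bounds follow from Proposition A.1. Finally, $T=O(\sqrt m)$ in (a) forces $S=\Omega(n)$. ∎

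The dependence on $S$ in Corollary 3.4 cannot be improved for codes in general, apart from logarithmic factors. See Proposition A.2.

## 4 Verifying matrix multiplication

Now all three matrices belong to the input.

**Theorem 4.1.** There is a constant $c>0$ such that the following holds over every finite field. A quantum circuit with space $S\le c\sqrt n$ that decides whether $AB=C$ for $n\times n$ matrices makes $\Omega(n^{7/4}/\sqrt S)$ queries. In particular, making $O(n^{5/3})$ queries requires $S=\Omega(n^{1/6})$.

We first restrict the problem so that the correct inputs form a linear space. Assume that $n$ is large, and put $\ell=\lfloor n/2\rfloor$ and $m=\lfloor\ell/8\rfloor$. Fix a matrix $G\in\mathbb F^{\ell\times m}$, with columns $g_1,\dots,g_m$, such that
$$|G\gamma|>m\quad\text{for all }\gamma\ne0.\tag{4}$$
Such a matrix exists. With $H_2$ the binary entropy function, a random $G$ violates (4) with probability at most $q^m\cdot2^{H_2(1/8)\ell}q^{m-\ell}\le2^{0.55\ell}q^{-3\ell/4}<1$.

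Let $X\in\mathbb F^{m\times\ell}$ have rows $x_i$, and let $Y\in\mathbb F^{\ell\times m}$ have columns $y_j$. Take
$$A=\begin{bmatrix}X&G^T\end{bmatrix},\qquad B=\begin{bmatrix}G\\Y\end{bmatrix},\qquad C\in\mathbb F^{m\times m},$$
and pad all three with zeros to size $n\times n$. The input is now $z=(X,Y,C)$. It is correct exactly when
$$C_{ij}=x_i\cdot g_j+g_i\cdot y_j\quad\text{for all }i,j\in[m].\tag{5}$$
For the rest of this section, $\mu$ chooses $X$ and $Y$ uniformly and defines $C$ by (5). The set $\mathcal E=[m]^2$ consists of the entries of $C$. The key lemma, proved in Section 4.1, is the following.

**Lemma 4.2.** Let $t=\lfloor m^{3/2}\rfloor$. Every segment $V$ with at most $t$ queries and space $S$ satisfies $\mathbb E_{z\sim\mu}\|K_V(z)\|=O(tS)$.

*Proof of Theorem 4.1 from Lemma 4.2.* Lemma 2.4 gives
$$\lceil T/t\rceil=\Omega\big(m/\sqrt{tS}\big)=\Omega\big(m^{1/4}/\sqrt S\big).$$
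If $c$ is small enough, this lower bound is at least $2$. Then $T\ge\frac t2\lceil T/t\rceil=\Omega(m^{7/4}/\sqrt S)$, and $m=\Theta(n)$. ∎

### 4.1 The sensitivity of small depth quantum circuits

We work in the Fourier basis of the input, as in Zhandry's recording of queries [Zha19]. If the Fourier frequency showed how the entry $C_e$ had been queried, then changing $C_e$ would amount to multiplying by a known phase. But by (5), a query to $C_{ij}$ is indistinguishable from many queries to $x_i$ and $y_j$. We therefore estimate this phase by decoding row $i$ and column $j$, and we discount a row or column that disagrees with too many others. This bounds the sensitivity on incoming states of low degree. A trace-moment argument then handles all incoming states.

**Frequencies.** A *frequency* is a tuple $\xi=(\alpha_1,\dots,\alpha_m,\beta_1,\dots,\beta_m)$ of vectors in $\mathbb F^\ell$. The functions
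$$|\xi\rangle=\chi\Big(\sum_i\alpha_i\cdot x_i+\sum_j\beta_j\cdot y_j\Big)$$
form an orthonormal basis of $L^2(\mu)$. A query with phase $p$ to an entry of $X$ or $Y$ adds $p$ to one coordinate of $\xi$. A query with phase $p$ to $C_e$, where $e=(i,j)$, adds $pg_j$ to $\alpha_i$ and $pg_i$ to $\beta_j$. We write the result as $\xi+p\kappa_e$.

A *representation* of $\xi$ consists of vectors $u_i,v_j\in\mathbb F^\ell$ and a matrix $\Gamma\in\mathbb F^{m\times m}$ with
$$\alpha_i=u_i+\sum_j\Gamma_{ij}\,g_j,\qquad\beta_j=v_j+\sum_i\Gamma_{ij}\,g_i.$$
Its *cost* is $\sum_i|u_i|+\sum_j|v_j|+|\Gamma|$. The cost of $\xi$ is the least cost of a representation. On the support of $\mu$, the functions of $z$ of degree at most $\Delta$ are exactly the span of the $|\xi\rangle$ of cost at most $\Delta$.

**Lemma 4.3 (Decoding Lemma).** Let $m\le\Delta\le m^2$. There are complex-valued functions $D_e$ on frequencies, one for each $e\in\mathcal E$, with the following properties.

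(a) $D_e(\xi+p\kappa_e)=\chi(p)D_e(\xi)$, and $D_e(\xi+p\kappa_{e'})=D_e(\xi)$ for $e'\ne e$.

(b) If $\xi$ has cost at most $\Delta$, then $\sum_e|D_e(\xi)-1|^2=O(\Delta)$.

(c) If $\xi$ has cost at most $\Delta-1$ and $\xi'$ differs from $\xi$ in one coordinate, then $\sum_e|D_e(\xi')-D_e(\xi)|^2=O(\Delta/m^3)$.

*Proof.* Fix a word of minimum weight in each coset of the column space of $G$. Then every $a\in\mathbb F^\ell$ is uniquely $a=u+G\,\mathrm{dec}(a)$, where $u$ is the chosen word of its coset. Put $\mathrm{dist}(a)=|u|$. Adding $G\gamma$ to $a$ adds $\gamma$ to $\mathrm{dec}(a)$ and preserves $\mathrm{dist}(a)$. By (4),
$$a=u+G\gamma\ \text{ and }\ |u|\le m/2\quad\Longrightarrow\quad\mathrm{dec}(a)=\gamma.\tag{6}$$

Let $\rho(y)$ equal $1$ for $y\le1$, equal $2-y$ on $[1,2]$, and equal $0$ for $y\ge2$. Put
$$s=8\Delta/m,\qquad w(a)=\rho\big(8\,\mathrm{dist}(a)/m\big).$$
Row $i$ and column $j$ each give an estimate for the entry $(i,j)$:
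$$P_{ij}=\mathrm{dec}(\alpha_i)_j,\qquad Q_{ij}=\mathrm{dec}(\beta_j)_i.$$
They *disagree* if $P_{ij}\ne Q_{ij}$. Define the *scores*
$$a_i=\sum_{j:\,P_{ij}\ne Q_{ij}}w(\beta_j),\qquad b_j=\sum_{i:\,P_{ij}\ne Q_{ij}}w(\alpha_i),$$
and the *trusts*
$$r_i=w(\alpha_i)\,\rho(a_i/s),\qquad c_j=w(\beta_j)\,\rho(b_j/s).$$
Finally set
$$D_{ij}(\xi)=\frac{r_i\,\chi(P_{ij})+c_j\,\chi(Q_{ij})}{\max(1,\ r_i+c_j)}.\tag{7}$$

*Part (a).* Adding $p\kappa_e$ adds $p$ to both $P_e$ and $Q_e$. It changes no other estimate, no distance and no disagreement. So it changes no trust, and (a) follows from (7).

*Part (b).* Fix a representation of cost at most $\Delta$. Call row $i$ *light* if $|u_i|\le m/8$, and column $j$ *light* if $|v_j|\le m/8$. Call the others *heavy*. There are at most $s$ heavy rows and columns in total.

A light row has $w(\alpha_i)=1$, and by (6) it has $P_{ij}=\Gamma_{ij}$ for all $j$. The corresponding facts hold for light columns. Thus a light row disagrees only with heavy columns, so its score is at most $s$. We obtain two facts, which also hold with rows and columns exchanged:

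- **(i)** Every light row has trust $1$.
- **(ii)** A row with positive trust has score less than $2s$, so it disagrees with fewer than $2s$ light columns.

Suppose that column $j$ is light. By (i) and (7), $D_{ij}=\chi(\Gamma_{ij})$ unless row $i$ has positive trust and disagrees with column $j$. Such a row is heavy. The symmetric statement holds when row $i$ is light. By (ii), there are at most $2s^2$ exceptions of these two kinds. At most $s^2$ further entries have both their row and their column heavy.

Hence $D_e\ne1$ for at most $|\Gamma|+3s^2$ entries. Since $|D_e|\le1$ and $s^2=64\Delta^2/m^2\le64\Delta$, part (b) follows.

*Part (c).* By symmetry, suppose that the changed coordinate lies in $\alpha_h$. Use primes for the quantities belonging to $\xi'$. Take a representation of $\xi$ of cost at most $\Delta-1$, and change one coordinate of $u_h$ to represent $\xi'$. Now call row $h$ light only if it is light in both representations. There are still at most $s$ heavy rows and columns, and (i) and (ii) hold at both $\xi$ and $\xi'$.

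If $w(\alpha_h)=w(\alpha_h')=0$, then row $h$ has trust $0$ and contributes to no column score, so no $D_e$ changes. Otherwise one of $\alpha_h,\alpha'_h$ has distance less than $m/4$, and (6) gives $\mathrm{dec}(\alpha_h)=\mathrm{dec}(\alpha'_h)$. All estimates, all disagreements and all row scores are then unchanged. With $\varepsilon=8/m$, we have $|w(\alpha_h')-w(\alpha_h)|\le\varepsilon$. So the only trusts that can change are:

- $r_h$, by at most $\varepsilon$;
- the trusts $c_j$ of the at most $s$ heavy columns, each by at most $\varepsilon/s$.

The expression (7) is $2$-Lipschitz in each of $r_i$ and $c_j$. Moreover, if $P_{ij}=Q_{ij}$ and at least one of row $i$ and column $j$ is light, then $D_{ij}=\chi(P_{ij})$ at both frequencies.

A row or column whose trust changes has positive trust at $\xi$ or at $\xi'$. By (ii), it contains at most $3s$ entries at which $D_e$ can change: fewer than $2s$ with a light partner that disagrees, and at most $s$ with a heavy partner. Using $(y+y')^2\le2y^2+2y'^2$, we get
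$$\sum_e|D_e(\xi')-D_e(\xi)|^2\le2\cdot3s\,(2\varepsilon)^2+2\cdot s\cdot3s\,(2\varepsilon/s)^2=O(s\varepsilon^2)=O(\Delta/m^3).\qquad∎$$

**Lemma 4.4.** Let $m\le\Delta\le m^2$, and let $V$ be a segment with at most $t\le m^{3/2}$ queries. Every function $g$ with values in $\mathbb C^{2^S}$ and degree at most $\Delta-t$ satisfies
$$\mathbb E_{z\sim\mu}\langle g(z),K_V(z)g(z)\rangle\le O(\Delta)\cdot\mathbb E_{z\sim\mu}\|g(z)\|^2.$$

*Proof.* We use the $L^2(\mu)$ norm on vector-valued functions. Let $V$, $V^e$, $O$ and $O^e$ denote pointwise multiplication by $V(z)$, $V(z^e)$, $O_z$ and $O_{z^e}$. All four are isometries. Let $D_e$ act by $|\xi\rangle\mapsto D_e(\xi)|\xi\rangle$. It commutes with every input-independent map. The quantity to be bounded is $\sum_e\|(V^e-V)g\|^2$, and
$$(V^e-V)g=V^e(I-D_e)g+(V^eD_e-D_eV)g+(D_e-I)Vg.\tag{8}$$
Both $g$ and $Vg$ have degree at most $\Delta$. By Lemma 4.3(b), the squared norms of the first and third terms each sum over $e$ to $O(\Delta)\|g\|^2$.

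For the middle term, consider one query. Fix a basis state of the query registers, with phase $p$, and a frequency $\xi$. The operator $O$ sends $|\xi\rangle$ to some $|\xi'\rangle$. The operator $O^e$ does the same, with an extra factor $\chi(p)$ if the queried entry is $C_e$. There are two cases.

- If the query is to $C$, then $O^eD_e-D_eO$ vanishes on this state, by Lemma 4.3(a).
- If the query is to $X$ or $Y$, then $O^eD_e-D_eO$ sends $|\xi\rangle$ to $(D_e(\xi)-D_e(\xi'))|\xi'\rangle$.

Distinct basis states have orthogonal images. So by Lemma 4.3(c), every $\psi$ of degree at most $\Delta-1$ satisfies
$$\sum_e\|(O^eD_e-D_eO)\psi\|^2=O(\Delta/m^3)\,\|\psi\|^2.\tag{9}$$

Let $V_{<\tau}$ be the part of the segment before query $\tau$, and let $V_{>\tau}$ be the part after $U_\tau$. Then
$$V^eD_e-D_eV=\sum_\tau V^e_{>\tau}\,U_\tau\,(O^eD_e-D_eO)\,V_{<\tau}.$$
Each $V_{<\tau}g$ is independent of $e$ and has degree at most $\Delta-1$. By (9) and the triangle inequality,
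$$\sum_e\|(V^eD_e-D_eV)g\|^2=O(t^2\Delta/m^3)\,\|g\|^2=O(\Delta)\,\|g\|^2.$$
Together with (8), this proves the lemma. ∎

The remaining step is the trace-moment argument as it is used in [DDL+26].

*Proof of Lemma 4.2.* Put $\Delta=3tS$ and $K=K_V$. If $\Delta>m^2$, then $\|K(z)\|\le4m^2=O(tS)$ for all $z$. Otherwise, let $\Pi$ be the orthogonal projection of $L^2(\mu;\mathbb C^{2^S})$ onto the functions of degree at most $2tS$. Since $2tS\le\Delta-t$, Lemma 4.4 shows that the positive semidefinite operator $\Pi K\Pi$ has norm at most some $\lambda=O(tS)$.

The matrix $K(z)$ has degree at most $2t$. Hence, for a constant unit vector $v$ and every $j\le S$, the function $K^jv$ lies in the range of $\Pi$. It follows that $K^Sv=(\Pi K\Pi)^Sv$, and so $\mathbb E_z\langle v,K(z)^Sv\rangle\le\lambda^S$. Summing over an orthonormal basis of $\mathbb C^{2^S}$ and applying Jensen's inequality gives
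$$\mathbb E_z\|K(z)\|\le\big(\mathbb E_z\operatorname{Tr}K(z)^S\big)^{1/S}\le(2^S\lambda^S)^{1/S}=2\lambda.\qquad∎$$

### 4.2 Related time-space tradeoff lower bounds

**Corollary 4.5.** The bound of Theorem 4.1 holds for deciding each of the following for $n\times n$ input matrices: $UW=I$; $UW=WU$; $M^2=0$; and $M^2=M$.

*Proof.* We have
$$\begin{bmatrix}I&A&C\\0&I&B\\0&0&I\end{bmatrix}\begin{bmatrix}I&-A&0\\0&I&-B\\0&0&I\end{bmatrix}=\begin{bmatrix}I&0&C-AB\\0&I&0\\0&0&I\end{bmatrix},$$
which handles inverses. For the other problems take
$$U=\begin{bmatrix}0&A&C&0\\0&0&0&0\\0&0&0&0\\0&0&0&0\end{bmatrix},\qquad W=\begin{bmatrix}0&0&0&0\\0&0&0&B\\0&0&0&-I\\0&0&0&0\end{bmatrix}.$$
Then $U^2=W^2=WU=0$, and the only block of $UW$ that can be nonzero is $AB-C$. With $M=U+W+\mathrm{diag}(I,0,0,I)$, each of $UW-WU$, $(U+W)^2$ and $M^2-M$ equals $UW$.

Every entry of these matrices is a constant or, up to sign, one entry of $A$, $B$ or $C$. So the reductions change the dimension, the number of queries and the space by constant factors. ∎

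## A Matching query algorithms

The algorithms combine Freivalds' fingerprints [Fre79] with amplitude amplification [BBHT98, BHMT02], which we use in the following form. Suppose that a unitary circuit with $Q$ queries and $S$ qubits raises a flag with probability either $0$ or at least $a$. Then there is a unitary circuit with $O(Q/\sqrt a)$ queries and $O(S+\log(1/a))$ qubits that raises a flag with probability $0$ or at least $9/10$, respectively.

**Proposition A.1.** For every fixed $A\in\mathbb F^{m\times n}$, the equation $Ax=b$ can be decided with bounded error in each of the following ways.

(a) With $O(n+\sqrt m)$ queries and $O(n\log q+\log m)$ qubits.

(b) For each $1\le r\le n$, with $O(n+\sqrt{mn}/r^{1/4})$ queries and $O(r\log(mnq))$ qubits.

*Proof.* For (a), store $x$ and search for an $i$ with $b_i\ne(Ax)_i$.

For (b), take an extension field $\mathbb K$ of $\mathbb F$ with $20m\le|\mathbb K|\le20mq$, and choose $\alpha\in\mathbb K$ uniformly. Divide $[m]$ into blocks of size $\lceil n/\sqrt r\rceil$, and divide the blocks into groups of $r$; the last block and the last group may be smaller. Call a block $I$ *marked* if
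$$\sum_{i\in I}\alpha^ib_i\ \ne\ \sum_{l=1}^n\Big(\sum_{i\in I}\alpha^iA_{il}\Big)x_l.$$
If $Ax=b$, no block is marked. Otherwise, fix a block containing an error. The difference of the two sides is a nonzero polynomial in $\alpha$ of degree at most $m$, so this block is marked with probability at least $19/20$.

To test a group, compute the right sides for all of its blocks in one pass over $x$. Then search the group for a marked block, at a cost of $O(\sqrt r\,\lceil n/\sqrt r\rceil)=O(n)$ queries to $b$. There are $O(1+m/(n\sqrt r))$ groups. Amplifying over a uniformly random group therefore uses
$$O\Big(n\sqrt{1+m/(n\sqrt r)}\Big)=O\big(n+\sqrt{mn}/r^{1/4}\big)$$
queries. It finds an error with probability at least $\frac{19}{20}\cdot\frac9{10}$. The memory holds $O(r)$ elements of $\mathbb K$ and $O(1)$ indices. ∎

**Proposition A.2.** Let $r\ge2$, $\beta\ge1$ and $q\ge m_0\ge r^2$. There is a linear code of length $m=\beta m_0$, with minimum distance at least $2$ and dual distance greater than $k=\beta r$, whose membership problem can be decided with $O(\sqrt{mk/r})$ queries and $O(r\log q+\log m)$ qubits.

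*Proof.* Divide the coordinates into $m_0$ blocks of size $\beta$. Require that the block sums form a Reed–Solomon codeword of dimension $r$. A word of weight one fails this condition. The dual words are the dual Reed–Solomon words with each symbol repeated $\beta$ times, so the nonzero ones have weight at least $\beta(r+1)$. Running Proposition A.1(a) on the block sums costs $O(\beta\sqrt{m_0})=O(\sqrt{mk/r})$ queries. ∎

Finally, we recall why $AB=C$ can be decided classically with $O(n^2)$ queries in space $O(\log(nq))$. Choose $\alpha$ and $\beta$ uniformly from an extension field of size between $20n$ and $20nq$, and compare
$$\sum_l\Big(\sum_i\alpha^iA_{il}\Big)\Big(\sum_j\beta^jB_{lj}\Big)\qquad\text{with}\qquad\sum_{i,j}\alpha^i\beta^jC_{ij}.$$
Each entry is read once. If $AB\ne C$, the difference is a nonzero polynomial of total degree at most $2n$, so it vanishes with probability at most $1/10$.
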